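\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Null form systems with unweighted data]{Scattering for wave systems with null forms in three dimensions with unweighted data}
\author{Claude}
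\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Semilinear wave systems on $\R^{1+3}$ with arbitrary quadratic null forms are shown to have global, scattering solutions for all regular data that are small in $H^s\times H^{s-1}$, $s>\frac32$. No spatial weight, symmetry or angular regularity is assumed. The range of $s$ is optimal. The uniform bounds lose an arbitrarily small number of derivatives, and this loss cannot be removed. The main tools are bilinear restriction estimates in $U^2$, a bilinear substitute for the $L^2_tL^\infty_x$ Strichartz estimate, and a growth bound of rough path type.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
Wave systems with null forms model the quadratic interactions in wave maps and in gauge theories. They read
\begin{equation}\label{NF}
\square u=\cQ(\partial u,\partial u),\tag{NF}
\end{equation}
where $u:\R^{1+3}\to\R^{n_0}$, $\square=\partial_t^2-\Delta$, $\partial=(\partial_t,\nabla)$, and the symmetric bilinear map $\cQ$ satisfies the \emph{null condition}
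\begin{equation}\label{eq:null}
\cQ(\zeta\otimes a,\zeta\otimes b)=0\qquad\text{for all null }\zeta\in\R^{1+3}\text{ and all }a,b\in\R^{n_0}.
\end{equation}
Equivalently, each component of the nonlinearity is a linear combination of the forms
\[
\cQ_0(v,w)=\partial_tv\,\partial_tw-\nabla v\cdot\nabla w,\qquad
\cQ_{\alpha\beta}(v,w)=\partial_\alpha v\,\partial_\beta w-\partial_\beta v\,\partial_\alpha w,
\]
applied to components of $u$. Our subject is the global behavior of solutions whose data $(u_0,u_1)=(u,\partial_tu)|_{t=0}$ are small in $H^s\times H^{s-1}$.

Without \eqref{eq:null}, small solutions can blow up \cite{Jo}. With it, Klainerman \cite{Kl} and Christodoulou \cite{Ch} proved global existence for small, smooth, localized data. The assumptions have since been relaxed, for instance in \cite{PS,HY} and very recently by Zhang and Zhou \cite{ZZ}, who assume smallness of angular derivatives. See also \cite{GLY,GY} for related equations with weakly decaying data. The global results for quadratic null forms in these works all use spatial weights or rotation fields.

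In unweighted spaces, Klainerman and Machedon proved local well-posedness for $s=2$ \cite{KM1}, and then for $s>\frac32$ for the forms $\cQ_0$ \cite{KM2} and $\cQ_{ij}$ \cite{KM3}. When only $\cQ_0$ occurs, Tataru \cite{Ta2} obtained global solutions for small data in $\dot B^{3/2}_{2,1}\times\dot B^{1/2}_{2,1}$, and Candy and Herr \cite{CH2} gave a proof based on $U^2$. These proofs use that the symbol of $\cQ_0$ vanishes to second order in the angle, whereas that of $\cQ_{\alpha\beta}$ vanishes only to first order. For general quadratic terms, Sterbenz proved global results in space dimensions six and higher \cite{St1}, and in dimension four with angular regularity \cite{St2}. To our knowledge, it has remained open whether smallness in $H^s\times H^{s-1}$ implies global existence for \eqref{NF}, for any value of $s$.

A global solution is said to \emph{scatter in $H^r$} as $t\to\infty$ if $\|\partial u(t)-\partial u^*(t)\|_{H^r}\to0$ for some solution of $\square u^*=0$, and likewise as $t\to-\infty$. The following theorem answers the question in the whole subcritical range.

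\begin{thm}\label{mainthm}
Let $s>\frac32$ and $\delta_0>0$, and assume \eqref{eq:null}. There is $\epsilon_0=\epsilon_0(s,\delta_0,\cQ)>0$ with the following property. If $(u_0,u_1)\in H^{s_*}\times H^{s_*-1}$ for some $s_*\ge3$ and
\[
\|(\nabla u_0,u_1)\|_{H^{s-1}}\le\epsilon_0,
\]
then \eqref{NF} has a unique global solution $u\in C(\R;H^{s_*})\cap C^1(\R;H^{s_*-1})$. For $0\le r\le s_*-1-\delta_0$ it scatters in $H^r$ as $t\to\pm\infty$, and
\begin{equation}\label{eq:main}
\sup_{t\in\R}\|\partial u(t)\|_{H^r}\lesssim_r\|(\nabla u_0,u_1)\|_{H^{r+\delta_0}}.
\end{equation}
\end{thm}

The $H^{s_*}$ norm may be arbitrarily large. We do not treat quasilinear or higher order terms. Both strict inequalities in the theorem are needed.

\begin{prop}\label{sharp}
\begin{enumerate}[label=\upshape(\roman*)]
\item For $\square u=\cQ_0(u,u)$ there are $C_c^\infty$ data, arbitrarily small in $H^{3/2}\times H^{1/2}$, whose solution blows up by time $1$.
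\item For the system $\square u^1=\square u^2=0$, $\square u^3=\cQ_{12}(u^1,u^2)$ and every $r\ge s-1$, the estimate \eqref{eq:main} with $\delta_0=0$ is false, however small $\epsilon_0$ is.
\end{enumerate}
\end{prop}

\subsection{Main difficulties and ideas of the proof}

Consider waves of frequencies $\mu\lesssim\lambda$ meeting at an angle $\theta=2^{-j}$. The null form contributes a factor $\theta$, and the interaction has modulation at least $\mu\theta^2$. The bilinear $L^2$ estimate then suggests
\begin{equation}\label{eq:toy}
\Big|\iint\theta\,f_\mu\,g_\lambda\,\overline{h_\lambda}\,dx\,dt\Big|\lesssim\theta\,(\mu\theta^2)^{-\frac12}\mu\,\|f\|\|g\|\|h\|=\mu^{\frac12}\|f\|\|g\|\|h\|.
\end{equation}
There is no decay as $\theta\to0$. A bounded time interval or some angular regularity would provide decay, and we have neither.

Borges and Chan \cite{BC} met a divergent dyadic sum in the low frequencies of the Klein--Gordon--Schr\"odinger system. They placed a transversal pair of waves in a space with exponents below $2$, using bilinear restriction estimates transferred to $U^2$ as in \cite{CH1,Ca}; see \cite{BBC} for a trilinear development. We apply this idea to the sum over angles. In \cite{BC} it gains a power of the small parameter, which is impossible here because Knapp examples saturate \eqref{eq:toy} at every angle. Instead it gains, for each of the three waves, a power of a quantity $N_j$ measuring concentration at angular scale $2^{-j}$. A fixed wave cannot concentrate at many scales, so the sum converges (Corollary \ref{sum}).

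The resulting constant grows with $\lambda/\mu$, and by Proposition \ref{sharp}(ii) it must. The low-high interactions therefore cannot be treated by a contraction. For general $\cQ$ no conservation law is available either. We prove that the linear flow they generate at frequency $\lambda$ grows at most by a factor $\lambda^{C\epsilon^2}$. The restriction estimate shows that each direction feels only $O(\log\lambda)$ angular scales, up to a negligible error. We then show that the norm can double only $O(1+\epsilon^2\log\lambda)$ times. This count has no room for an additional factor $\log\log\lambda$, which is what the failure of the $L^2_tL^\infty_x$ estimate \cite{KM1,MS} would cause in a direct argument. We avoid it by estimating just two iterated integrals and using Lyons' extension argument \cite{Ly}, with a count of intervals in the spirit of \cite{CLL}.

Finally, the part of $f_\mu$ away from the light cone can resonate with $g_\lambda\overline{h_\lambda}$. In higher dimensions it is controlled by $L^1_tL^\infty_x$ norms \cite{KlT,Ta1,St1}. We replace these by integrals against the density of a piecewise free wave, allowing a small power of the number of pieces.

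\subsection{Outline of the paper}
Section \ref{s2} contains the first order formulation and the resonance analysis. Section \ref{s3} introduces the function spaces and proves the growth bound for an abstract linear equation. In Section \ref{s4} we prove the bilinear and trilinear estimates (Subsections \ref{ss:bil} and \ref{ss:tri}), control the high modulations (Subsection \ref{ss:Z}), and apply the growth bound to the low-high interactions (Subsection \ref{ss:LH}). Theorem \ref{mainthm} and Proposition \ref{sharp} are proved in the last two subsections.

\section{Preliminaries}\label{s2}

\subsection{Notation}
Constants in $\lesssim$ may depend on $\cQ$ and on the small parameters $\delta,\gamma$. A constant $C$ in an exponent is absolute. Throughout, $\eta=\frac1{20}$. The letters $\lambda,\mu,\nu$ range over $2^\Z$, and $\mu\ll\lambda$ means $\mu\le2^{-20}\lambda$. Fix an even $\varphi\in C_c^\infty(-2,2)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. Let $P_\lambda=\varphi(|D|/\lambda)-\varphi(2|D|/\lambda)$. A function \emph{has frequency} $\lambda$ if its spatial Fourier support lies in $\{\lambda/16\le|\xi|\le16\lambda\}$. Intervals that share only an endpoint count as disjoint.

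A \emph{wave} is a function $\phi:\R\to L^2(\R^3)$ together with a sign $\pm$. Its \emph{profile} is $e^{\pm it|D|}\phi(t)$, and it is \emph{free} if the profile is constant. We write its frequencies as $\xi=r\omega$ with $r=\pm|\xi|$, and call $\omega\in S^2$ the \emph{direction}. Conjugation reverses the sign and preserves directions. For a bounded function $a$ on $S^2$, $a\phi$ denotes the action of the Fourier multiplier $a(\omega)$. The operator $Q_{\le L}$ applies $\varphi(D_t/L)$ to the profile, and $Q_{>L}=1-Q_{\le L}$, $Q_{\le\infty}=1$.

For $j\ge0$ let $\cC_j$ be the partition of $S^2$ into its nonempty intersections with half-open dyadic cubes of side $2^{-j}$. In each cell $\kappa\in\cC_j$ fix a point $\omega_\kappa$. A ball of radius $R2^{-j}$, $R\ge1$, meets $O(R^2)$ cells.

\subsection{Setup of the system and resonance analysis}
Let $U^\pm=\frac12(\partial_t\mp i|D|)u$, a wave of sign $\pm$. Then $\partial u=\sum_\pm(1,-\omega)\otimes U^\pm$, and \eqref{NF} becomes
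\begin{equation}\label{eq:first}
(\partial_t\pm i|D|)U^\pm=B(U,U):=\sum_{\pm_1,\pm_2}B(U^{\pm_1},U^{\pm_2}).
\end{equation}
The symmetric bilinear operator $B$ has symbol $\frac12\cQ(\ell_1\otimes\cdot\,,\ell_2\otimes\cdot)$, where $\ell_i=(1,-\omega_i)$. We write $U_\lambda=P_\lambda U$.

For $\kappa\in\cC_j$ let $\varphi_\kappa(\omega)=\varphi(2^{j-2}|\omega-\omega_\kappa|)$, which equals $1$ if $j=0$. For $j\ge1$ let $\psi_\kappa=\varphi_{\hat\kappa}-\varphi_\kappa$, where $\hat\kappa\in\cC_{j-1}$ contains $\kappa$. By telescoping, $\sum_{j\ge1}\sum_{\kappa\in\cC_j}\psi_\kappa(\omega_1)\1_\kappa(\omega_2)=1$ for $\omega_1\ne\omega_2$. Moreover,
\begin{equation}\label{eq:sep}
2\cdot2^{-j}\le|\omega_1-\omega_2|\le20\cdot2^{-j}\qquad\text{for }\omega_1\in\supp\psi_\kappa,\ \omega_2\in\kappa.
\end{equation}
This gives a decomposition $B=\sum_{j\ge1}B_j$. By \eqref{eq:null} we may replace $\ell_1$ in the symbol by $\ell_1-\ell_2=(0,(\omega_\kappa-\omega_1)+(\omega_2-\omega_\kappa))$. Hence each component of $B_j$ is a sum of boundedly many expressions
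\begin{equation}\label{eq:Bj}
2^{-j}\sum_{\kappa\in\cC_j}a_\kappa\phi_1\cdot b_\kappa\phi_2,
\end{equation}
where $a_\kappa$ is $\psi_\kappa$ or a component of $2^j(\omega-\omega_\kappa)\psi_\kappa$, and $|b_\kappa|\lesssim\1_\kappa$. All estimates are proved for each such expression, so we identify $B_j$ with \eqref{eq:Bj}. We suppress components and signs.

\begin{lemma}[Nonresonance]\label{res}
Let $r_1\omega_1+r_2\omega_2+r_3\omega_3=0$ with $\nu_i/16\le|r_i|\le16\nu_i$, and let $\omega_1,\omega_2$ obey the bounds in \eqref{eq:sep}. Put $\Lambda=\max\nu_i/\min\nu_i$.
\begin{enumerate}[label=\upshape(\roman*)]
\item $|r_1+r_2+r_3|\ge10c_0\min(\nu_1,\nu_2)4^{-j}$ for an absolute constant $c_0>0$.
\item $\dist(\omega_3,\{\pm\omega_2\})\le30\cdot2^{-j}|r_1/r_3|$.
\item If $j\ge5$, the three directions have mutual distances $\gtrsim2^{-j}/\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
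Part (i) follows from $(r_1+r_2+r_3)(r_1+r_2-r_3)=r_1r_2|\omega_1-\omega_2|^2$. Parts (ii) and (iii) follow from $|r_3||\omega_3\times\omega_2|=|r_1||\omega_1\times\omega_2|$ and the same identity with $1$ and $2$ exchanged.
\end{proof}

Thus, for $H=c_0\min(\nu_1,\nu_2)4^{-j}$, each summand of $B_j(Q_{\le H}\phi_1,Q_{\le H}\phi_2)$ has modulation at least $6H$, whichever sign we assign to it.

\section{Resolution spaces}\label{s3}

\subsection{Linear theory}

\begin{lemma}\label{kernel}
\begin{enumerate}[label=\upshape(\roman*)]
\item If $\chi\in C_c^\infty(0,\infty)$ and $|a|\le1$, the kernel of $e^{it|D|}\chi(|D|)a$ is bounded by $C_\chi\min\{|\supp a|,|t|^{-1}\}$.
\item If $\chi$ is a bump function adapted to a ball with center $\xi_0$ and radius $\rho\le|\xi_0|/2$, the kernel of $e^{it|D|}\chi(D)$ is $O(\rho|\xi_0|/|t|)$.
\item For $\kappa\in\cC_j$, the kernel of $e^{it|D|}a_\kappa P_\mu$ is $O(\mu^34^{-j})$ in $L^\infty$ and $O(\langle\mu4^{-j}t\rangle^2)$ in $L^1$.
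\end{enumerate}
\end{lemma}

\begin{proof}
In (i), radial integration gives the bound $\int_{S^2}|a(\sigma)|\langle t\pm x\cdot\sigma\rangle^{-2}d\sigma$. Part (ii) is due to Klainerman and Tataru \cite{KlT}. It follows by stationary phase on the planes orthogonal to $\xi_0$, on which the Hessian of $|\xi|$ is comparable to $|\xi_0|^{-1}$. In (iii), rescale the box of size $\mu\times\mu2^{-j}\times\mu2^{-j}$ containing the support to a unit cube. After a linear function is subtracted, all derivatives of the phase are $O(\mu4^{-j}|t|)$.
\end{proof}

For $f\in L^2$ with a given sign, we measure angular concentration by
\[
D_f(\omega)=\Big(\int_0^\infty|\hat f(\pm r\omega)|^2r^2dr\Big)^{\frac12},\qquad
N_j(f)=\Big\|2^j\int_\kappa D_f\,d\omega\Big\|_{\ell^4(\kappa\in\cC_j)}.
\]
This seminorm is invariant under the free flow, and $N_j(af)\le\|a\|_\infty N_j(f)$. By Cauchy--Schwarz, for $\Omega\subset S^2$ and $\kappa\in\cC_j$,
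\begin{equation}\label{eq:N}
N_j(\1_\Omega f)\lesssim\min\{1,2^j|\Omega|^{\frac12}\}\|f\|_2,\qquad
\|\1_\kappa f\|_\infty\lesssim\nu^{\frac32}2^{-j}N_j(f),
\end{equation}
where in the second bound $f$ has frequency $\nu$. For a wave let $N_j(\phi)=\sup_tN_j(\phi(t))$. Then $N_j(Q_{\le L}\phi)\lesssim N_j(\phi)$.

\subsection{Resolution spaces}
We use the spaces of \cite{KoT,HHK}. Let $\cH$ be a Hilbert space. An \emph{$M$-step function} is a sum $\sum_{k=1}^M\1_{I_k}v_k$ with $v_k\in\cH$ and disjoint, possibly unbounded, intervals $I_k=[s_k,t_k)$. It is an \emph{atom} if $\sum\|v_k\|^2\le1$, and $U^2$ is the corresponding atomic space. The $V^q$ norm of a right-continuous function is the sum of its supremum norm and its $q$-variation. For fixed $T<\infty$ let $\cI F(t)=\int_0^t\1_{[0,T)}F$. No constant will depend on $T$.

For waves, these notions refer to the profile, so that $\cI$ is the Duhamel operator. A \emph{test wave of length $M$} is a wave whose profile is an $M$-step function bounded by $1$ in $L^2$.

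\begin{prop}\label{UV}
Let $1\le q<2$ and $F\in L^1([0,T];\cH)$.
\begin{enumerate}[label=\upshape(\roman*)]
\item $V^q\subset U^2\subset V^2$. The operators $Q_{\le L}$ and $\1_{[s,t)}$ are uniformly bounded on these spaces, and $\|Q_{>L}v\|_{L^p\cH}\lesssim L^{-1/p}\|v\|_{V^p}$ for $1\le p\le2$.
\item If $\|v\|_{L^\infty\cH}\le1$ and $\|v\|_{V^2}^2\le M$, $M\ge1$, then $v=\sum_{m\ge0}v_m$, where $v_m$ has $O(4^mM)$ steps and $\|v_m\|_{L^\infty\cH}\lesssim2^{-m}$.
\item $\|\cI F\|_{U^2}\lesssim\sup\{|\int_0^T\langle F,h\rangle dt|:\|h\|_{V^2}\le1\}$.
\item If $|\int_0^T\langle F,h\rangle dt|\le\|h\|_{U^2}^{1-\gamma}\|h\|_{L^\infty\cH}^\gamma$ for all step functions $h$, and $q>\frac2{1+\gamma}$, then $\|\cI F\|_{V^q}\lesssim1$.
\item If operators $\Pi_i$ satisfy $\sum\|\Pi_iv\|^2\le K\|v\|^2$ on $\cH$, they satisfy the same bound on $U^2$.
\item If $\phi$ has frequency $\nu$, $\frac1p+\frac1r=\frac12$ and $p>2$, then $\|\phi\|_{L^p_tL^r_x}\lesssim\nu^{2/p}\|\phi\|_{U^2}$.
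\end{enumerate}
\end{prop}

\begin{proof}
For (i)--(iii) see \cite[Section 2]{HHK}. In (iv), the norms of the increments of $\cI F$ over $M$ disjoint intervals sum to at most $M^{(1-\gamma)/2}$. So the $m$-th largest is at most $m^{-(1+\gamma)/2}$. Parts (v) and (vi) are checked on atoms, the latter by the Strichartz estimates.
\end{proof}

If $\phi=\sum\1_{I_k}\phi_k$ is an atom with free waves $\phi_k$, then $Q_{\le L}\phi=\sum w_k(t)\phi_k$ with $\sum|w_k|\lesssim1$. Thus for every multiplier $a$ and $0<L\le\infty$ we have, pointwise,
\begin{equation}\label{eq:atom}
|aQ_{\le L}\phi|^2\lesssim\sum_k|a\phi_k|^2.
\end{equation}

For $0<\gamma\le1$ write
\[
[\phi]_{j,\gamma}=\|\phi\|_{U^2}^{1-\gamma}N_j(\phi)^\gamma.
\]
Any positive $\gamma$ is enough to sum over $j$. The next lemma makes this precise; its proof is the usual decomposition by level sets, compare \cite{MVV,KeT}. It applies to waves with a prescribed sign, Fourier support and time interval of support.

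\begin{lemma}\label{scales}
\begin{enumerate}[label=\upshape(\roman*)]
\item If $p_j$ are seminorms with $p_j(\phi)\le[\phi]_{j,\gamma}$, then $\|p_j(\phi)\|_{\ell^2_j}\lesssim\|\phi\|_{U^2}$. The same holds for seminorms defined only on free waves.
\item Let $T_j$ be bilinear forms with $|T_j(g,h)|\le n_j^\gamma[g]_{j,\gamma}[h]_{j,\gamma}$, where $\|n\|_{\ell^2}\lesssim1$. Then, with $\gamma'=\gamma/(2+\gamma)$,
\[
\sum_j|T_j(g,h)|\lesssim\big(\|g\|_{U^2}\|h\|_{U^2}\big)^{1-\gamma'}\sup_j|T_j(g,h)|^{\gamma'}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Given $f\in L^2$, choose nested sets $E_n$, $n\ge0$, of measure $4^{-n}|S^2|$ on which $D_f$ takes its largest values. Let $f^{(n)}=\1_{E_n\setminus E_{n+1}}f$ and $d_n=2^{-n}\|D_{f^{(n)}}\|_\infty$. Then $\|d\|_{\ell^2}\lesssim\|f\|_2$ and $\|f^{(n)}\|_2\lesssim d_n$. The sequence defining $N_j(f^{(n)})$ is $O(d_n)$ in $\ell^2$ and $O(2^{-|n-j|}d_n)$ in $\ell^\infty$. Apply this to each step of each atom. We find that $\phi=\sum_n\phi^{(n)}$ in $U^2$, with
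\[
[\phi^{(n)}]_{j,\gamma}\lesssim2^{-\gamma|n-j|/2}d_n,\qquad\|d\|_{\ell^2}\lesssim\|\phi\|_{U^2}.
\]
Young's convolution inequality gives (i). In (ii) it gives $|T_j(g,h)|\le n_j^\gamma e_je_j'$ with $\|e\|_{\ell^2}\lesssim\|g\|_{U^2}$ and $\|e'\|_{\ell^2}\lesssim\|h\|_{U^2}$. By H\"older's inequality, this sequence lies in $\ell^{1-\gamma'}$.
\end{proof}

At widely separated times, the $L^2_tL^\infty_x$ estimate holds with no loss.

\begin{lemma}\label{sample}
Let $\phi$ have frequency $\mu$. For $j\ge1$ let $L_j>0$, and let $\cT_j\subset\R$ consist of at most $M$ points at mutual distances at least $M^44^j/\mu$. Then
\[
\sum_j\sum_{t\in\cT_j}4^j\sup_{\kappa\in\cC_j}\|a_\kappa Q_{\le L_j}\phi(t)\|_\infty^2\lesssim\mu^3\|\phi\|_{U^2}^2.
\]
\end{lemma}

\begin{proof}
By scaling and \eqref{eq:atom}, assume that $\mu=1$ and $\phi$ is free. Choose a cell $\kappa$ and a point $x$ for each pair $(j,t)$. It suffices to bound the Gram matrix of the functionals $\phi(0)\mapsto2^ja_\kappa\phi(t,x)$, in which we insert a smooth radial cutoff. For $j'=j+d\ge j$, Lemma \ref{kernel}(i) bounds the entries of the block $(j,j')$ by $C2^{-d}\min\{1,4^{j'}/|t-t'|\}$. If $2^d\ge M^{3/2}$, the block has norm $\lesssim M2^{-d}\le2^{-d/3}$. Otherwise both $\cT_j$ and $\cT_{j'}$ are $M4^{j'}$-separated, so all row and column sums are $O(2^{-d})$. These bounds are summable in $d$.
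\end{proof}

\subsection{A growth bound for linear equations}
For $A:\R\to\mathcal L(\cH)$, $l\in\Z$ and an interval $I$, put
\[
\beta_l(A,I)^2=2^{-l}\sup_{\|v\|=1}\int_I\big(\|A(t)v\|^2+\|A(t)^*v\|^2\big)dt.
\]

\begin{defi}\label{adm}
A family $A_l,W_l\in C(\R;\mathcal L(\cH))$, $l\in\Z$, with $\sum_l\sup_t(\|A_l\|+\|W_l\|)<\infty$ is \emph{$\epsilon$-admissible} if there is a sequence with $\|e\|_{\ell^2}\le\epsilon$ such that, for every $M\ge1$:
\begin{enumerate}[label=\upshape(A\arabic*)]
\item the Fourier transform of $A_l$ vanishes on $\{|\tau|<c_02^l\}$;
\item for any $M$ disjoint bounded intervals $I$,
\[
\sum_I\beta_l(A_l,I)^2\le e_l^2M^\eta,\qquad\sum_I\Big\|\int_IW_l\,dt\Big\|\le e_lM^\eta;
\]
\item $\sum_l\sum_{t\in\cT_l}4^{-l}\|A_l(t)\|^2\le\epsilon^2$ whenever each $\cT_l$ consists of at most $M$ points at mutual distances at least $M^42^{-l}$.
\end{enumerate}
\end{defi}

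The parameter $\epsilon$ is subadditive under addition of families.

\begin{lemma}\label{single}
Consider an admissible family. Let $g,h$ be bounded by $1$ in $L^\infty\cH$ and by $M^{1/2}\ge1$ in $V^2$, with $h$ compactly supported. Then
\[
\Big|\int\langle(A_l+W_l)g,h\rangle dt\Big|\lesssim e_lM^{\frac{1+\eta}2}.
\]
\end{lemma}

\begin{proof}
Proposition \ref{UV}(ii) and (A2) bound the contribution of $W_l$ by $Ce_lM^\eta$. They also give $\|A_lg\|_{L^2\cH}+\|A_l^*Q_{\le L}h\|_{L^2\cH}\lesssim2^{l/2}e_lM^{\eta/2}$. Take $L=c_02^{l-3}$. By (A1), the contribution of $A_l$ equals
\[
\int\langle A_lg,Q_{>L}h\rangle dt+\int\langle Q_{>L}g,A_l^*Q_{\le L}h\rangle dt,
\]
and Proposition \ref{UV}(i) finishes the proof.
\end{proof}

\begin{prop}\label{growth}
Let $(A_l,W_l)$ be $\epsilon$-admissible with $\epsilon\le1$. Suppose that $A_l=\Pi_lA_l\Pi_l$ and $W_l=\Pi_lW_l\Pi_l$ for orthogonal projections with $\sum_l\Pi_l\le K$, where $K\ge1$. Put $\cA=\sum_l(A_l+W_l)$. Then every solution of $g'=\cA g+F$ on $[0,T]$, extended by constants, satisfies
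\[
\|g\|_{U^2}\lesssim K^C2^{C\epsilon^2K}\big(\|g(0)\|+\|\cI F\|_{U^2}\big).
\]
\end{prop}

\begin{proof}
For $I=[t_0,t_1]$, let $X^{(n)}_I$ be the integral of $\cA(s_n)\cdots\cA(s_1)$ over $t_0<s_1<\dots<s_n<t_1$. The propagator from $t_0$ to $t_1$ is $S_I=1+\sum_{n\ge1}X_I^{(n)}$.

\textbf{Step 1}: \emph{the first two integrals.}
By (A1), $A_l=G_l'$, where $2^lG_l(t)=\int k(\tau)A_l(t-2^{-l}\tau)d\tau$ for a fixed $k\in L^1$. Hence $2^lG_l$ obeys the bounds on $A_l$ in (A2) and (A3), up to a constant. Let $\beta_l(I)=\beta_l(A_l,I)+\beta_l(2^lG_l,I)$, and set
\[
x_l(I)=\begin{cases}(2^l|I|)^{1/2}\beta_l(I),&2^l|I|\le1,\\ \|G_l(t_0)\|+\|G_l(t_1)\|,&2^l|I|>1.\end{cases}
\]
Then $X_l=\int_IA_l$ has norm at most $x_l$. In the second case $x_l\lesssim\beta_l$, by the one-dimensional Sobolev inequality on $I$. We claim that $X_{l,l'}=\int_IA_l(t)\int_{t_0}^tA_{l'}(t')\,dt'dt$ satisfies
\begin{equation}\label{eq:second}
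\|X_{l,l'}\|\le x_lx_{l'}+2^{-|l-l'|/2}\beta_l\beta_{l'}.
\end{equation}
If $2^{\max(l,l')}|I|\le1$, this is Cauchy--Schwarz. Otherwise we use
\[
X_{l,l'}=\int_IA_lG_{l'}-X_lG_{l'}(t_0)\quad(l\le l'),\qquad
X_{l,l'}=G_l(t_1)X_{l'}-\int_IG_lA_{l'}\quad(l>l'),
\]
test against two vectors, and apply Cauchy--Schwarz to the integrals.

Let $y_l(I)$ be the $\frac54$-variation on $I$ of a primitive of $W_l$. Define
\[
b(I)=\sup_{\|v\|=1}\sum_lx_l(I)\|\Pi_lv\|,\qquad
\alpha(I)=b(I)+\|\beta_l(I)\|_{\ell^2}+K^{\frac12}\|y_l(I)\|_{\ell^2}.
\]
Let $w(I)$ be the supremum of $\sum_J\alpha(J)^{5/2}$ over finite families of disjoint intervals $J\subset I$. It is superadditive. The integrals of $\sum A_l$ and $\sum W_l$ over $J$ have norm at most $\alpha(J)$. So their primitives have $\frac52$-variation at most $w(I)^{2/5}$ on $I$.

By \eqref{eq:second} and $X_{l,l'}=\Pi_lX_{l,l'}\Pi_{l'}$, we have $\|\sum_{l,l'}X_{l,l'}\|\lesssim\alpha(I)^2$. For the rest of $X^{(2)}_I$ we use Young's inequality \cite{Yo}: if $\frac1p+\frac1{p_1}>1$, then $\|\int_IY'(t)(X(t)-X(t_0))dt\|$ is bounded by a constant times the product of the $p$-variation of $X$ and the $p_1$-variation of $Y$ on $I$. Pairing one $W_l$, in either order, with $\sum A_{l'}$ or $\sum W_{l'}$ thus gives an operator of norm $\lesssim y_l(I)w(I)^{2/5}$. This operator carries $\Pi_l$ on one side, so we can sum in $l$ by Cauchy--Schwarz. Altogether,
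\begin{equation}\label{eq:levels}
\|X_I^{(n)}\|\le C_nw(I)^{2n/5}
\end{equation}
for $n=1,2$.

\textbf{Step 2}: \emph{the higher integrals.}
We prove \eqref{eq:levels} for $n\ge3$ by induction, as in \cite{Ly}. The sum of $X^{(n)}_J$ over the intervals $J$ of a partition of $I$ tends to zero with the mesh. A partition with $m$ interior points has adjacent intervals $J<J'$ with $w(J\cup J')\le\min(1,2/m)w(I)$. Merging them changes the sum by $\sum_{k=1}^{n-1}X_{J'}^{(k)}X_J^{(n-k)}$. Remove the interior points one at a time. Since $\sum_m\min(1,2/m)^{6/5}<\infty$, we get \eqref{eq:levels} with $C_n=C\sum_{k=1}^{n-1}C_kC_{n-k}$. This is the Catalan recursion, so $C_n\le C^n$ for a larger $C$. Consequently there is $c\in(0,1)$ such that $w(I)\le c$ implies $\|S_I\|<2$.

\textbf{Step 3}: \emph{counting doublings.}
We claim that for any $M$ disjoint intervals,
\begin{equation}\label{eq:count}
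\sum_I\alpha(I)^2\lesssim\epsilon^2(K+M^{2\eta}).
\end{equation}
The $\beta_l$ are covered by (A2). Also by (A2), the $m$-th largest increment of $\int W_l$ over disjoint intervals is at most $e_lm^{\eta-1}$. Hence $\sum_Iy_l(I)^2\le y_l(\R)^2\lesssim e_l^2$. Finally, splitting the sum over $l$ at $2^l|I|=M^4$ gives
\[
b(I)^2\lesssim\log(2M)\sum_l\beta_l(I)^2+K\sum_{2^l|I|>M^4}x_l(I)^2.
\]
For fixed $l$, the left endpoints of the intervals with $2^l|I|>M^4$ are $M^42^{-l}$-separated, and so are the right endpoints. Thus (A3) bounds the sum over $I$ of the last term by $C\epsilon^2K$. This proves \eqref{eq:count}.

Suppose that $M_0$ disjoint intervals satisfy $w(I)>c$. In each choose disjoint subintervals $J$ with $\sum_J\min(1,\alpha(J))^{5/2}\ge c$. List all the numbers $\alpha(J)$ as $\alpha_1\ge\alpha_2\ge\cdots$. By \eqref{eq:count}, $\alpha_m^2\lesssim\epsilon^2(K/m+m^{-9/10})$. Therefore
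\[
cM_0\le\sum_m\min(1,\alpha_m^2)^{5/4}\lesssim1+\epsilon^2K.
\]
Cutting an interval each time the propagator from the previous cut reaches norm $2$, we conclude that
\begin{equation}\label{eq:S}
\sup_I\|S_I\|\lesssim2^{C\epsilon^2K}.
\end{equation}

\textbf{Step 4}: \emph{the $U^2$ bound.}
Let $\sigma(I)$ be the norm of $\int_I\langle\cA g,h\rangle dt$ as a form on $U^2\times V^2$. Let $\sigma_l(I)$ be the norm of its $l$-th summand on $V^2\times V^2$. By Proposition \ref{UV}(v), $\sigma(I)^2\lesssim K\sum_l\sigma_l(I)^2$. Gluing unit vectors of $V^2$ along $M$ disjoint intervals produces a function of norm $O(M^{1/2})$. So Lemma \ref{single} gives $\sigma_l(I)\lesssim e_l$ and $\sum_I\sigma_l(I)\lesssim e_lM^{(1+\eta)/2}$. Hence $\sum_I\sigma(I)^2\lesssim KM^{(1+\eta)/2}$.

Since $\sigma(I)$ is continuous in the endpoints, $[0,T]$ splits into $O(K^3)$ intervals on which $\sigma(I)$ is below a small absolute constant. On such an interval $[t_0,t_1]$, Proposition \ref{UV}(iii) bounds the $U^2$ norm of any solution by $C\|g(t_0)\|+C\|\cI F\|_{U^2}$. Apply this first with $g(t_0)=0$. Superposition and \eqref{eq:S} then bound $g$ at all the division points. Now apply it to $g$ itself and sum over the intervals.
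\end{proof}

\section{Multilinear estimates}\label{s4}

\subsection{Bilinear restriction estimates}\label{ss:bil}
We begin with the substitute for the $L^2_tL^\infty_x$ estimate. Part (ii) uses Tataru's plane wave decomposition \cite{Ta2}. Bilinear estimates in which one factor lies in a space weaker than $U^2$ also appear in \cite{Ca,CH2}.

\begin{prop}\label{L2}
Let $\phi\in U^2$ have frequency $\nu$ and Fourier support in a ball of radius $\rho\lesssim\nu$. Below, $g$ is any test wave, of any length $M$.
\begin{enumerate}[label=\upshape(\roman*)]
\item $\|\phi g\|_{L^2_{t,x}}^2\lesssim\rho\nu\log(2M)\|\phi\|_{U^2}^2$.
\item There is a sequence depending only on $\phi$ and the ball, with $\|e\|_{\ell^2}\lesssim\|\phi\|_{U^2}$, such that for $0<L\le\infty$
\[
\sum_{\kappa\in\cC_j}\|a_\kappa'Q_{\le L}\phi\cdot b_\kappa'g\|_{L^2_{t,x}}^2\le\rho^{\frac12}\nu^{\frac32}M^\eta e_j^2.
\]
Here $a_\kappa',b_\kappa'$ are any angular multipliers bounded by $1$ such that $\supp a_\kappa'$ lies within $20\cdot2^{-j}$ of $\omega_\kappa$ and at distance at least $2^{-j}$ from $\supp b_\kappa'$.
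\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:atom} and conjugation, we may assume that $\phi=e^{-it|D|}f$ and that $g$ has sign $+$.

(i) After a finite decomposition, the radius of the ball is at most $|\xi_0|/4$, where $\xi_0$ is its center. Let $\Gamma$ be the doubled ball. For $M=1$, by Plancherel and Cauchy--Schwarz it suffices to show, for all $\xi'$, that the distribution of $\Psi(\xi)=|\xi|+|\xi'-\xi|$ on $\Gamma$ has density $O(\rho\nu)$. Slice $\Gamma$ into discs orthogonal to $\xi_0$. On each disc $\Psi$ is convex with Hessian $\gtrsim\nu^{-1}$. In polar coordinates about its minimum point on the disc, $\partial_r\Psi\gtrsim r/\nu$. So each disc contributes a density $O(\nu)$, as required.

For general $M$, take a bump function $\chi$ adapted to $\Gamma$ and equal to $1$ on the original ball. Let $Y_If=\1_I\,g\,e^{-it|D|}\chi(D)f$. If $I$ lies to the left of $I'$, Lemma \ref{kernel}(ii) shows that the kernel of $Y_IY_{I'}^*$ has norm $O(\rho\nu/|t-t'|)$ on $L^2_x$. Hilbert's inequality gives $\|Y_IY_{I'}^*\|\lesssim\rho\nu$, and hence
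\[
\|Y_{I\cup I'}\|^2\le\max\{\|Y_I\|^2,\|Y_{I'}\|^2\}+C\rho\nu.
\]
Halving the number of steps repeatedly proves (i).

(ii) Write $\phi=\int_{S^2}\phi^\sigma(t-x\cdot\sigma)d\sigma$, where $\|\phi^\sigma\|_{L^2(\R)}\lesssim\nu D_f(\sigma)$. The map $\xi\mapsto\xi-|\xi|\sigma$ is injective off a ray and has Jacobian $|\omega-\sigma|^2/2$. So a free wave $g$ has $L^2$ norm $\lesssim\||\omega-\sigma|^{-1}g(0)\|_2$ on each plane $t-x\cdot\sigma=\text{const}$. Thus, for free $g$,
\[
\|a_\kappa'\phi\cdot b_\kappa'g\|_{L^2_{t,x}}\lesssim\nu\Big(2^j\int_{\supp a_\kappa'}D_f\Big)\big\|(1+2^j|\omega-\omega_\kappa|)^{-1}g(0)\big\|_2.
\]
Since $\sum_\kappa(1+2^j|\omega-\omega_\kappa|)^{-4}\lesssim1$, Cauchy--Schwarz bounds the sum in (ii) by $CM\nu^2N_j(f)^2$. By (i), it is also at most $C\rho\nu\log(2M)\|f\|_2^2$. The geometric mean with weight $\eta/2$ on the first bound is $\lesssim\rho^{1/2}\nu^{3/2}M^\eta[\phi]_{j,\eta/2}^2$. The best constant $e_j$ is a seminorm in $f$, so Lemma \ref{scales}(i) applies.
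\end{proof}

The case $M=1$ also gives $\|\phi g\|_{L^2_{t,x}}\lesssim(\rho\nu)^{1/2}\|\phi\|_{U^2}\|g\|_{U^2}$. To go below $L^2$ we use the following theorem.

\begin{thm}[Wolff \cite{Wo}]\label{wolff}
Let $p>\frac32$. Let $\phi_1,\phi_2$ be free waves on $\R^{1+3}$ of sign $+$, with Fourier supports in $\{|\xi|\sim1\}$ and directions in two fixed small caps at positive distance. Then $\|\phi_1\phi_2\|_{L^p_{t,x}}\lesssim\|\phi_1(0)\|_2\|\phi_2(0)\|_2$.
\end{thm}

\begin{prop}\label{restr}
There is $c>0$ with the following property. Let $\phi_1,\phi_2$ have frequencies $\nu_1,\nu_2\in[1,\Lambda]$ and directions within $cd/\Lambda$ of $\sigma_1,\sigma_2$ respectively, where $d=|\sigma_1-\sigma_2|>0$. Then
\[
\|\phi_1\phi_2\|_{L^{8/5}_{t,x}}\lesssim\Lambda d^{-\frac12}\|\phi_1\|_{U^2}\|\phi_2\|_{U^2}.
\]
\end{prop}

\begin{proof}
Suppose first that both waves are free. By conjugation they have sign $+$. Let $\zeta_i=\nu_i(1,\sigma_i)$ and $m=(\nu_1\nu_2)^{1/2}d/2$. A Lorentz transformation sends $\zeta_1,\zeta_2$ to $m(1,e_1),m(1,-e_1)$. For a frequency $\zeta=(|\xi|,\xi)$ of $\phi_1$, the Minkowski product with $\zeta_2$ is $\sim m^2$, and that with $\zeta_1$ is $O(c^2m^2)$. So the image of $\zeta$ has size $\sim m$ and direction $e_1+O(c)$. The same holds for $\phi_2$ with $-e_1$. The $L^p_{t,x}$ norms and the $\dot H^{1/2}$ norms of free waves are Lorentz invariant. Theorem \ref{wolff} and scaling therefore give the bound $Cm^{-1/2}\prod\|\phi_i(0)\|_{\dot H^{1/2}}$, which suffices.

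For atoms we argue as in \cite{Ca}. We have $|\phi_1\phi_2|^2\le\sum_{k,k'}|\phi_{1,k}\phi_{2,k'}|^2$. Apply the free estimate to $\sum_k\pm\phi_{1,k}$ and $\sum_{k'}\pm\phi_{2,k'}$ with independent random signs, and use Khintchine's inequality.
\end{proof}

\subsection{Trilinear estimates -- summation over angles}\label{ss:tri}
Let $\phi_1,\phi_2,\phi_3$ have frequencies $\nu_1,\nu_2,\nu_3$, with $\phi_3$ supported in $[0,T)$. Put $\nu=\min\nu_i$, $\Lambda=\max\nu_i/\nu$, and
\[
T_j(\phi_1,\phi_2,\phi_3)=\iint B_j(\phi_1,\phi_2)\,\phi_3\,dx\,dt.
\]
Let $T_j^\cK$ be the part coming from the cells in $\cK\subset\cC_j$.

\begin{prop}\label{tri}
Let $\gamma_0=\frac1{25}$. For $j\ge5$,
\[
|T_j^\cK|\lesssim\nu^{\frac12}\Lambda^C\|\phi_1\|_{U^2}^{1-\gamma_0}\sup_{\kappa\in\cK}N_j(a_\kappa\phi_1)^{\gamma_0}\,[\phi_2]_{j,\gamma_0}[\phi_3]_{j,\gamma_0}.
\]
For $j<5$, $|T_j|\lesssim\nu^{1/2}\Lambda^C\|\phi_1\|_{U^2}\|\phi_2\|_{U^2}\|\phi_3\|_{U^2}^{1-\gamma_0}\|\phi_3\|_{L^\infty L^2}^{\gamma_0}$.
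\end{prop}

\begin{proof}
Rescale to $\nu=1$ and let $\theta=2^{-j}$. In the term indexed by $\kappa$, Lemma \ref{res}(ii) lets us restrict $\phi_3$ to directions within $C\Lambda\theta$ of $\pm\omega_\kappa$. These sets have overlap $O(\Lambda^2)$. Split each of the three factors into $O(\Lambda^C)$ angular pieces whose diameter is a small multiple of $\theta\Lambda^{-2}$. By Lemma \ref{res}(i), we may assume that one piece $\psi$ carries $Q_{>H}$ with $H\gtrsim\theta^2$. The other two, $\psi'$ and $\psi''$, may carry a harmless $Q_{\le H}$.

\textbf{Case I}: $j\ge5$. By Lemma \ref{res}(iii), Proposition \ref{restr} applies to any two pieces of a triple that contributes. Using also Proposition \ref{UV}(i) and \eqref{eq:N},
\begin{align*}
\|Q_{>H}\psi\|_{L^{5/2}_{t,x}}&\le\|Q_{>H}\psi\|_{L^2_{t,x}}^{4/5}\|Q_{>H}\psi\|_{L^\infty_{t,x}}^{1/5}\lesssim\Lambda^C\theta^{-\frac35}[\psi]_{j,\gamma_0},\\
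\|\psi'\psi''\|_{L^{5/3}_{t,x}}&\le\|\psi'\psi''\|_{L^{8/5}_{t,x}}^{24/25}\|\psi'\psi''\|_{L^\infty_{t,x}}^{1/25}\lesssim\Lambda^C\theta^{-\frac25}[\psi']_{j,\gamma_0}[\psi'']_{j,\gamma_0}.
\end{align*}
The powers of $\theta$ cancel the factor $\theta$ in \eqref{eq:Bj}. We sum in $\kappa$ by H\"older's inequality and Proposition \ref{UV}(v), since $3(1-\gamma_0)\ge2$.

\textbf{Case II}: $j<5$. If $\psi$ comes from $\phi_3$, the same proof works by \eqref{eq:sep}. Otherwise place $Q_{>H}\psi$ in $L^2_{t,x}$ and the other two pieces in $L^4_{t,x}$. Then use Proposition \ref{UV}(vi) and $\|\cdot\|_{L^4_{t,x}}\le\|\cdot\|_{L^3L^6}^{3/4}\|\cdot\|_{L^\infty L^2}^{1/4}$.
\end{proof}

As a result, any bound that is uniform in the angle can be summed at almost no cost.

\begin{coro}\label{sum}
For every $\delta>0$ there is $q=q(\delta)\in(1,2)$ with the following property. Fix $\phi_1$ and $A\gtrsim\nu^{1/2}\|\phi_1\|_{U^2}$. Suppose that $|T_j(\phi_1,g,h)|\le A\|g\|_{U^2}\|h\|_{U^2}$ for all $j$ and all $g,h$ of frequencies $\nu_2,\nu_3$. Then the part of $\cI B(\phi_1,g)$ of frequency $\nu_3$ has $V^q$ norm $\lesssim A\Lambda^\delta\|g\|_{U^2}$.
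\end{coro}

\begin{proof}
Let $n_j=N_j(\phi_1)/\|\phi_1\|_{U^2}$, which is bounded in $\ell^2$ by Lemma \ref{scales}(i). Take a geometric mean of the hypothesis and Proposition \ref{tri}, with a small weight on the latter. For some $\gamma=\gamma(\delta)>0$ and all $j\ge5$ we get $|T_j|\lesssim A\Lambda^\delta n_j^\gamma[g]_{j,\gamma}[h]_{j,\gamma}$. Since $N_j(h)\lesssim\|h\|_{L^\infty L^2}$, Lemma \ref{scales}(ii) gives
\[
\sum_{j\ge5}|T_j|\lesssim A\Lambda^\delta\|g\|_{U^2}\|h\|_{U^2}^{1-\gamma\gamma'}\|h\|_{L^\infty L^2}^{\gamma\gamma'}.
\]
The same geometric mean gives this bound for each $j<5$. Apply Proposition \ref{UV}(iv).
\end{proof}

From now on we fix $0<\delta\le\frac1{100}$ and $q=q(\delta)$.

\begin{coro}\label{HH}
If $\nu_1\sim\nu_2\gtrsim\lambda$, then $\|\cI P_\lambda B(\phi_1,\phi_2)\|_{V^q}\lesssim\lambda^{1/2}(\nu_2/\lambda)^\delta\|\phi_1\|_{U^2}\|\phi_2\|_{U^2}$.
\end{coro}

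\begin{proof}
By Corollary \ref{sum}, it suffices to show $|T_j|\lesssim\lambda^{1/2}\prod\|\phi_i\|_{U^2}$ for $\nu_3=\lambda$. One factor carries $Q_{>H}$ with $H\sim\nu_24^{-j}$. We place it in $L^2_{t,x}$, which together with the factor $2^{-j}$ gives $\nu_2^{-1/2}$. If it is $\phi_1$ or $\phi_2$, Proposition \ref{L2}(i) applied to $\phi_3$ bounds the remaining product in $L^2_{t,x}$ with constant $\lambda$. If it is $\phi_3$, split $\phi_1$ and $\phi_2$ into frequency cubes of side $\lambda$. Each cube interacts with boundedly many others, and Proposition \ref{L2}(i) gives the constant $(\lambda\nu_2)^{1/2}$. In both cases we sum over cells and cubes by Cauchy--Schwarz.
\end{proof}

\subsection{High modulations of the solution}\label{ss:Z}
Let $U\in C([0,T];H^2)$ solve \eqref{eq:first}, and extend it to $\R$ by free waves. Put $m(\mu)=\min(\mu,\mu^{-1})$. In this subsection and the next we assume, for a small $\epsilon>0$, that
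\begin{equation}\label{eq:boot}
y_\mu:=\mu^{\frac12}\|U_\mu\|_{V^q}\le\epsilon\,m(\mu)^{6\delta}\qquad\text{for all }\mu.
\end{equation}
With $L=c_0\mu4^{-j}$, define
\begin{equation}\label{eq:z}
z_{\mu,j}=\sup\,M^{-\eta}\sum_{k=1}^M2^{-j}\int_{I_k}\!\int|a_{\kappa_k}Q_{>L}U_\mu|\,|g_k|^2\,dx\,dt.
\end{equation}
The supremum is over all test waves $\sum_{k\le M}\1_{I_k}g_k$ and all cells $\kappa_k\in\cC_j$, as well as over signs, components, and the finitely many choices of $a_\kappa$.

\begin{prop}\label{Z}
If $\epsilon$ is small enough, then $\|z_{\mu,j}\|_{\ell^2_j}\lesssim\epsilon^2m(\mu)^{5\delta}$.
\end{prop}

\begin{proof}
Let $\theta=2^{-j}$ and $F=\1_{[0,T)}B(U,U)$. We have $Q_{>L}U^\pm=\cG_LF$, where
\[
\cG_LF(t)=\int\mathfrak k(L\tau)e^{\mp i\tau|D|}F(t-\tau)\,d\tau,\qquad\mathfrak k=\1_{(0,\infty)}-\1_{(0,\infty)}*\check\varphi.
\]
The function $\mathfrak k$ is bounded and rapidly decreasing. Bernstein's inequality gives $z_{\mu,j}\lesssim\mu^{1/2}\|P_\mu F\|_{L^1L^2}$. Since $F\in L^1H^2$, the number $Z=\sup_{\mu,j}m(\mu)^{-5\delta}z_{\mu,j}$ is finite.

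By symmetry, $F$ is a sum of terms $B_{j'}(\phi_1,\phi_2)$ with $\phi_1=U_{\nu_1}$, $\phi_2=\1_{[0,T)}U_{\nu_2}$ and $\nu_1\le\nu_2$. Only $\nu_1\ll\nu_2\sim\mu$ and $\nu_1\sim\nu_2\gtrsim\mu$ contribute. Let $\Lambda$ be the largest ratio among $\mu,\nu_1,\nu_2$, and put
\[
\theta'=2^{-j'},\qquad H=c_0\nu_1\theta'^2,\qquad L'=\max(L,H).
\]
On such a term we split $\cG_L=\cG_{L'}+(\cG_L-\cG_{L'})$.

By Lemma \ref{kernel}(iii), for any $F'$ and $L''\ge L$, the contribution of $\cG_{L''}F'$ to \eqref{eq:z} is at most
\begin{equation}\label{eq:G}
\frac{C\theta}{L''}\sup\,M^{-\eta}\sum_k\int_{I_k}\!\int|F'|\,(p_k*|g_k|^2)\,dx\,dt.
\end{equation}
Here the supremum is also over $p_k(x)\ge0$ with $\|p_k\|_1\le1$ and $\|p_k\|_\infty\le\mu^3\theta^2$. In the $k$-th integral we may omit any part of $F'$ annihilated by $a_{\kappa_k}P_\mu$. Each $g_k$ can be translated separately, so bounds for test waves remain true with $p_k*|g_k|^2$ in place of $|g_k|^2$.

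\textbf{Case I}: \emph{the operator $\cG_{L'}$.}
Split $\phi_1,\phi_2$ into frequency cubes of side $\mu$. Each cube interacts with boundedly many others. Given a test wave $g$ and $\kappa'\in\cC_{j'}$, write $g=g'+g''$, where $g'$ contains the directions at distance at least $\theta'$ from $\supp a_{\kappa'}$. By \eqref{eq:sep}, those of $g''$ are at distance at least $\theta'$ from $\kappa'$. For each pair of cubes,
\[
|a_{\kappa'}\phi_1\cdot b_{\kappa'}\phi_2||g|^2\le|a_{\kappa'}\phi_1\cdot g'|\,|b_{\kappa'}\phi_2\cdot g|+|a_{\kappa'}\phi_1\cdot g|\,|b_{\kappa'}\phi_2\cdot g''|.
\]
Apply Proposition \ref{L2}(ii) to the factors containing $g'$ or $g''$, and Proposition \ref{L2}(i) to the others. After Cauchy--Schwarz in cells and cubes, \eqref{eq:G} is bounded by
\[
\frac{C\theta\theta'}{L'}\,\nu_1\nu_2\Big(\frac\mu{\nu_2}\Big)^{\frac34}e_{j'},\qquad\|e\|_{\ell^2}\lesssim\|\phi_1\|_{U^2}\|\phi_2\|_{U^2}.
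\]
We have $\theta\theta'/L'\sim(\mu\nu_1)^{-1/2}\min(L/H,H/L)^{1/2}$. So the sum over $j'$ has $\ell^2_j$ norm $\lesssim(\mu/\nu_2)^{1/4}y_{\nu_1}y_{\nu_2}$.

\textbf{Case II}: \emph{the operator $\cG_L-\cG_H$, with $H>L$.}
This operator localizes to modulations at most $2H$. By Lemma \ref{res}(i), we may replace $B_{j'}(\phi_1,\phi_2)$ by
\[
B_{j'}(Q_{>H}\phi_1,\phi_2)+B_{j'}(Q_{\le H}\phi_1,Q_{>H}\phi_2).
\]
Let $F'$ be either term. Let $\psi\in\{\phi_1,\phi_2\}$ be the wave on which $Q_{>H}$ acts, and let $\chi$ be the other. Since $\theta<\theta'(\nu_1/\mu)^{1/2}$, Lemma \ref{res}(ii) lets us keep only $O(1+\nu_1^2/\mu^2)$ cells $\kappa'$ on each $I_k$. Define $\Theta=(\mu^{3/2}\theta)^{-1}\sum_k\1_{I_k}\,p_k*|g_k|^2$. Then
\begin{equation}\label{eq:Theta}
\Theta\le\mu^{\frac32}\theta,\qquad\Theta^2\le\sum_k\1_{I_k}\,p_k*|g_k|^2.
\end{equation}
By \eqref{eq:G}, the contribution of $F'$ is bounded by a constant times
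\[
J=\mu^{\frac12}\sup\,M^{-\eta}\iint|F'|\,\Theta\,dx\,dt.
\]
We fix $\psi$ and bound $J$ in two ways, as a seminorm in an arbitrary $\chi\in U^2$ of the given frequency.

\emph{A uniform bound.} If $\chi$ has frequency $\sim\nu_1$, place $Q_{>H}\psi$ in $L^2_{t,x}$. Proposition \ref{L2}(i) and \eqref{eq:Theta} give
\begin{equation}\label{eq:J1}
J\lesssim\mu^{\frac12}\theta'H^{-\frac12}\nu_1\|\psi\|_{V^q}\|\chi\|_{U^2}\sim(\mu\nu_1)^{\frac12}\|\psi\|_{V^q}\|\chi\|_{U^2}.
\end{equation}
Otherwise $\psi=U_{\nu_1}$ and $\nu_1\ll\nu_2\sim\mu$, so $O(1)$ cells occur on each $I_k$. Apply Cauchy--Schwarz with the weight $\theta'|a_{\kappa'}Q_{>H}U_{\nu_1}|$. By \eqref{eq:z} and \eqref{eq:Theta}, the integral of $\Theta^2$ against it is $\lesssim z_{\nu_1,j'}M^\eta$. If $\chi$ is a test wave of length $M'$, the integral of $|b_{\kappa'}\chi|^2$ is $\lesssim z_{\nu_1,j'}(M+M')^\eta$. Proposition \ref{UV}(ii) then yields, for general $\chi$,
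\begin{equation}\label{eq:J2}
J\lesssim\mu^{\frac12}z_{\nu_1,j'}\|\chi\|_{U^2}.
\end{equation}

\emph{A decaying bound.} Let $\gamma=\frac1q-\frac12$ and $r=2/\gamma$, and rescale to $\mu=1$. We use H\"older's inequality in $L^qL^2\times L^{q'}L^r\times L^\infty L^{2/(1-\gamma)}$. The first norm is at most $CH^{-1/q}\|\psi\|_{V^q}$. The third is at most $\theta^\gamma$, by \eqref{eq:Theta}. The pair $((1-\gamma)q',(1-\gamma)r)$ is allowed in Proposition \ref{UV}(vi). Interpolating it with \eqref{eq:N}, we see that the pieces $\chi_{\kappa'}$ occurring in $F'$ satisfy
\[
\Big(\sum_{\kappa'}\|\chi_{\kappa'}\|_{L^{q'}L^r}^{q'}\Big)^{\frac1{q'}}\lesssim\Lambda^C\theta'^\gamma[\chi]_{j',\gamma}.
\]
Only $O(\Lambda^2)$ cells occur at each time, and $\theta'\cdot\theta'^{-2/q}=\theta'^{-2\gamma}$. Undoing the scaling,
\begin{equation}\label{eq:J3}
J\lesssim(\mu\nu_1)^{\frac12}\Lambda^C(\theta/\theta')^\gamma\|\psi\|_{V^q}[\chi]_{j',\gamma}.
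\end{equation}

Take a geometric mean of \eqref{eq:J1} or \eqref{eq:J2} with \eqref{eq:J3}, with a small weight on the latter. This replaces $\Lambda^C$ by $\Lambda^{\delta/2}$ and $\gamma$ by some $\gamma_1\in(0,\delta)$. Lemma \ref{scales}(i), applied to the seminorms $\sup_j(\theta'/\theta)^{\gamma_1}J$, gives
\[
J\le\Lambda^{\frac\delta2}(\theta/\theta')^{\gamma_1}e_{j'},\qquad
\|e\|_{\ell^2}\lesssim(\mu/\nu_2)^{\frac12}\big(y_{\nu_1}+Zm(\nu_1)^{5\delta}\big)y_{\nu_2}.
\]
As $\theta/\theta'\le\Lambda^{1/2}$, the sum over $j'$ has $\ell^2_j$ norm $\lesssim\Lambda^\delta\|e\|_{\ell^2}$.

Combining the two cases with \eqref{eq:boot},
\[
\|z_{\mu,j}\|_{\ell^2_j}\lesssim\epsilon(\epsilon+Z)\Big(\sum_{\nu_1\lesssim\mu}\Big(\frac\mu{\nu_1}\Big)^\delta m(\nu_1)^{5\delta}m(\mu)^{6\delta}+\sum_{\nu_2\gtrsim\mu}\Big(\frac\mu{\nu_2}\Big)^{\frac14}m(\nu_2)^{11\delta}\Big)\lesssim\epsilon(\epsilon+Z)m(\mu)^{5\delta}.
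\]
Since $Z<\infty$, it follows that $Z\lesssim\epsilon^2$, and the proposition follows.
\end{proof}

\subsection{Trilinear estimates -- low-high interactions}\label{ss:LH}
Fix $\lambda$. Let $\cH$ be the space of pairs $(v^+,v^-)$ of $L^2$ functions of frequency $\lambda$, and let $\mathbf P$ be the sharp projection to that frequency. For a wave $f$ of frequency $\mu\ll\lambda$, define operators on $\cH$ by
\[
(\cA_j[f](t)v)^\pm=2e^{\pm it|D|}\mathbf P\big(B_j(f(t),e^{-it|D|}v^+)+B_j(f(t),e^{it|D|}v^-)\big).
\]
Let $\cA[f]=\sum_j\cA_j[f]$ and $c_\mu=\epsilon\,m(\mu)^{5\delta}$. When $f=U_\mu$, we sum over both signs.

\begin{prop}\label{LH}
For $\mu\ll\lambda$, $2^l=\mu4^{-j}$ and $L=c_02^l$, put
\[
A_l=\cA_j[Q_{\le L}U_\mu],\qquad W_l=\cA_j[Q_{>L}U_\mu],
\]
and let $A_l=W_l=0$ for all other $l$. This family is $Cc_\mu$-admissible. Moreover,
\begin{equation}\label{eq:LH}
\|\cI\cA[U_\mu]g\|_{V^q}\lesssim c_\mu(\lambda/\mu)^\delta\|g\|_{U^2}.
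\end{equation}
\end{prop}

\begin{proof}
Let $\theta=2^{-j}$. By Lemma \ref{res}(ii), the output of the cell $\kappa$ has directions in the $\theta$-neighborhood $\kappa^*$ of $\kappa\cup(-\kappa)$. These sets have bounded overlap. Therefore
\[
\|\cA_j[f](t)\|\lesssim\theta\sup_\kappa\|a_\kappa f(t)\|_\infty\lesssim\theta^2\mu^{\frac32}\|f(t)\|_2.
\]
This gives continuity and summability. Together with Lemma \ref{sample}, it also gives (A3). Condition (A1) follows from Lemma \ref{res}(i).

Let $g$ be the pair of free waves with profile $v$. By orthogonality,
\[
\|\cA_j[f]v\|^2+\|\cA_j[f]^*v\|^2\lesssim\theta^2\sum_\kappa\big(\|a_\kappa f\cdot b_\kappa g\|_2^2+\|a_\kappa f\cdot\1_{\kappa^*}g\|_2^2\big).
\]
For $j\ge5$, $\kappa^*$ is at distance at least $\theta$ from $\supp a_\kappa$. Since $2^{-l}\theta^2\mu^2=\mu$, Proposition \ref{L2}(ii) gives the first bound in (A2). For $j<5$ we use Proposition \ref{L2}(i). Next, Cauchy--Schwarz in $(t,x)$ and then in $\kappa$ gives
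\[
\Big\|\int_IW_l\,dt\Big\|\lesssim\theta\sup_{\kappa,g}\int_I\!\int|a_\kappa Q_{>L}U_\mu|\,|g|^2\,dx\,dt,
\]
where $g$ runs over free waves of norm $1$. So the second bound in (A2) follows from Proposition \ref{Z}.

Finally, Lemma \ref{single} supplies the hypothesis of Corollary \ref{sum} with $A=Cc_\mu$, and \eqref{eq:LH} follows.
\end{proof}

\begin{prop}\label{linear}
Let $\lambda\ge2$, let $\epsilon$ be small depending on $\delta$ and $\cQ$, and put $\cA=\sum_{\lambda^{-1}\le\mu\ll\lambda}\cA[U_\mu]$. Every solution of $g'=\cA g+F$ on $[0,T]$, extended by constants, satisfies
\[
\|g\|_{U^2}\lesssim\lambda^\delta\big(\|g(0)\|+\|\cI F\|_{U^2}\big).
\]
\end{prop}

\begin{proof}
Let $R\ge2$ be a large absolute integer, and let $K=(4R+2)\log_2\lambda$. Call $\kappa\in\cC_j$ \emph{heavy} for $\mu$ if $\|a_\kappa U_\mu\|_{U^2}>\lambda^{-R}\|U_\mu\|_{U^2}$ for some choice of $a_\kappa$, sign and component. By Proposition \ref{UV}(v), there are $O(\lambda^{2R})$ heavy cells for each pair $(\mu,j)$.

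Let $\Omega_l$ be the union of the sets $\kappa^*$ over the heavy cells with $\mu4^{-j}=2^l$ and $\lambda^{-1}\le\mu\ll\lambda$. Let $\Omega_l'=\bigcup_{l'\le l-K}\Omega_{l'}$. Then
\begin{equation}\label{eq:Omega}
|\Omega_l|\lesssim\lambda^{2R+1}2^l,\qquad|\Omega_l'|\lesssim\lambda^{-2R-1}2^l\le\lambda^{-2R}4^{-j}\quad\text{if }2^l=\mu4^{-j}.
\end{equation}
Define $\Pi_l=\1_{\Omega_l\setminus\Omega_l'}$ for $l<-K$, $\Pi_l=1$ for $|l|\le K$, and $\Pi_l=0$ for $l>K$. A direction lies in at most $K$ of the sets $\Omega_l\setminus\Omega_l'$, so $\sum\Pi_l\le4K$.

Let $\cA^\flat$ be obtained from $\cA$ by replacing each $\cA_j[U_\mu]$ with $\Pi_l\cA_j[U_\mu]\Pi_l$, where $2^l=\mu4^{-j}$. By Proposition \ref{LH} and $\sum c_\mu\lesssim\epsilon$, it comes from an $O(\epsilon)$-admissible family. For small $\epsilon$, Proposition \ref{growth} gives the claim with $\cA^\flat$ in place of $\cA$. It therefore suffices to prove
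\begin{equation}\label{eq:error}
\|\cI(\cA-\cA^\flat)g\|_{U^2}\lesssim\epsilon\lambda^{-1}\|g\|_{U^2},
\end{equation}
since this term can then be absorbed.

Fix $\mu$, and let $E_j(g,h)=T_j(U_\mu,g,h)-T_j(U_\mu,\Pi_lg,\Pi_lh)$. The case $l>K$ does not occur, so $E_j=0$ unless $l<-K$, and then $j\ge5$. Proposition \ref{tri} gives
\begin{equation}\label{eq:E1}
|E_j(g,h)|\lesssim c_\mu\lambda^Cn_j^{\gamma_0}[g]_{j,\gamma_0}[h]_{j,\gamma_0},\qquad\|n\|_{\ell^2}\lesssim1.
\end{equation}
We also have
\begin{equation}\label{eq:E2}
|E_j(g,h)|\lesssim c_\mu\lambda^{C-R\gamma_0}\|g\|_{U^2}\|h\|_{U^2}.
\end{equation}
For the cells that are not heavy, this follows directly from Proposition \ref{tri}. The set $\cK$ of heavy cells involves only directions of $g$ and $h$ in $\Omega_l$, so it contributes
\[
T_j^\cK(U_\mu,\1_{\Omega_l'}g,h)+T_j^\cK(U_\mu,\Pi_lg,\1_{\Omega_l'}h).
\]
By \eqref{eq:N} and \eqref{eq:Omega}, $N_j(\1_{\Omega_l'}g)\lesssim\lambda^{-R}\|g\|_{U^2}$, and likewise for $h$. So Proposition \ref{tri} again gives \eqref{eq:E2}.

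Apply Lemma \ref{scales}(ii) to \eqref{eq:E1}, and bound the supremum there by the geometric mean of \eqref{eq:E1} and \eqref{eq:E2}. For an absolute $\gamma_2>0$,
\[
\sum_j|E_j(g,h)|\lesssim c_\mu\lambda^{C-R\gamma_2}\|g\|_{U^2}\|h\|_{U^2}^{1-\gamma_2}\|h\|_{L^\infty L^2}^{\gamma_2}.
\]
Choose $R$ with $C-R\gamma_2\le-1$. Parts (iv) and (i) of Proposition \ref{UV}, and summation in $\mu$, give \eqref{eq:error}.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}
Take $\delta=\min\{\frac1{100},\frac{\delta_0}2,\frac18(s-\frac32)\}$. By the classical local theory (see \cite{So}), there is a unique local solution in $CH^{s_*}\cap C^1H^{s_*-1}$, and it continues as long as $\|\partial u(t)\|_\infty$ stays bounded. Time reversal preserves \eqref{eq:null}, so we consider $t\ge0$. Let $T$ be smaller than the lifespan, extend $U$ as in Subsection \ref{ss:Z}, and put
\[
x_\lambda=\|U_\lambda\|_{V^q},\qquad\Sigma_\lambda=\sum_{\nu\ge2^{-20}\lambda}(\lambda/\nu)^{\frac14}x_\nu,\qquad\mathcal X_r(T)=\|\langle\lambda\rangle^rx_\lambda\|_{\ell^2}.
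\]
For $0\le r\le s_*-1$, $\mathcal X_r(T)$ is finite and continuous in $T$, because $B(U,U)\in C_tH^{s_*-1}$.

Assume that $\mathcal X_{1/2+6\delta}(T)\le\epsilon$. This implies \eqref{eq:boot}. We claim that
\begin{equation}\label{eq:key}
x_\lambda\lesssim\langle\lambda\rangle^{2\delta}\|U_\lambda(0)\|_2+\epsilon\langle\lambda\rangle^{-\delta}\Sigma_\lambda.
\end{equation}
With $\tilde U_\lambda=\sum_{\lambda/4\le\nu\le4\lambda}U_\nu$, write
\[
P_\lambda B(U,U)=2\sum_{\mu\ll\lambda}P_\lambda B(U_\mu,\tilde U_\lambda)+\mathcal R_\lambda,
\]
where $\mathcal R_\lambda$ collects the interactions with $\nu_1\sim\nu_2\gtrsim\lambda$. Corollary \ref{HH} and \eqref{eq:boot} give
\begin{equation}\label{eq:R}
\|\cI\mathcal R_\lambda\|_{V^q}\lesssim\epsilon\langle\lambda\rangle^{-5\delta}\Sigma_\lambda.
\end{equation}
For $\lambda\le1$, \eqref{eq:key} follows from \eqref{eq:LH} and \eqref{eq:R}.

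Let $\lambda\ge2$. Denote by $k_\lambda$ the kernel of $P_\lambda$ and by $\tau_y$ translation by $y$. Then
\[
\mathcal R_{\lambda,\mu}:=P_\lambda B(U_\mu,\tilde U_\lambda)-B(U_\mu,U_\lambda)=\int k_\lambda(y)B(\tau_yU_\mu-U_\mu,\tau_y\tilde U_\lambda)\,dy.
\]
The difference $\tau_yU_\mu-U_\mu$ is the convolution of $U_\mu$ with a kernel of $L^1$ norm $O(\mu|y|)$. So $\mathcal R_{\lambda,\mu}$ is an integral, of total mass $O(\mu/\lambda)$, of terms $\tau_{y'}B(U_\mu,\tau_{y''}\tilde U_\lambda)$. By \eqref{eq:LH},
\begin{equation}\label{eq:rest}
\sum_{\mu\ll\lambda}\|\cI\mathcal R_{\lambda,\mu}\|_{V^q}\lesssim\epsilon\lambda^{-5\delta}\Sigma_\lambda,\qquad
\sum_{\mu<\lambda^{-1},\,\mu\ll\lambda}\|\cI B(U_\mu,U_\lambda)\|_{V^q}\lesssim\epsilon\lambda^{-3\delta}\Sigma_\lambda.
\end{equation}
Thus the profile $g$ of $U_\lambda$ solves $g'=\cA g+F$, with $\cA$ as in Proposition \ref{linear}. By \eqref{eq:R} and \eqref{eq:rest}, $\|\cI F\|_{V^q}\lesssim\epsilon\lambda^{-3\delta}\Sigma_\lambda$. Hence
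\[
\|g\|_{U^2}\lesssim\lambda^\delta\|U_\lambda(0)\|_2+\epsilon\lambda^{-2\delta}\Sigma_\lambda.
\]
By \eqref{eq:LH}, $\|\cI\cA g\|_{V^q}\lesssim\epsilon\lambda^\delta\|g\|_{U^2}$. Inserting this in $g=g(0)+\cI\cA g+\cI F$ proves \eqref{eq:key}.

Schur's test turns \eqref{eq:key} into
\begin{equation}\label{eq:X}
\mathcal X_r\le C_r\|U(0)\|_{H^{r+2\delta}}+C_r\epsilon\,\mathcal X_{\max(r-\delta,0)},\qquad0\le r\le s_*-1-2\delta,
\end{equation}
with $C_r$ bounded for $r\le1$. Fix $\epsilon$ so small that the last term can be absorbed when $r\le1$. Since $\frac12+8\delta\le s-1$, we get $\mathcal X_{1/2+6\delta}(T)\lesssim\epsilon_0$. For $\epsilon_0$ small compared with $\epsilon$, a continuity argument shows that our assumption holds up to the lifespan.

Finitely many iterations of \eqref{eq:X} now give $\mathcal X_r(T)\lesssim_r\|U(0)\|_{H^{r+2\delta}}$ in the whole range of $r$, uniformly in $T$. The choice $r=2-2\delta>\frac32$ bounds $\|\partial u\|_\infty$. So the solution is global, and \eqref{eq:main} holds.

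Letting $T\to\infty$, the profile of each $U_\lambda$ has finite $q$-variation on $[0,\infty)$, and therefore converges in $L^2$. By dominated convergence in $\lambda$, the profile of $U$ converges in $H^r$. Since $U^-=\overline{U^+}$, the limit defines a real solution of $\square u^*=0$ with $\|\partial u(t)-\partial u^*(t)\|_{H^r}\to0$. \qed

\subsection{Proof of Proposition \ref{sharp}}
(i) We use Nirenberg's transformation: $v=1-e^{-u}$ solves $\square v=0$. For $u_0=0$, the value $v(1,0)$ is the mean of $u_1$ over the unit sphere. Surface measure on the sphere does not belong to $H^{-1/2}$. So this mean equals $1$ for some $u_1\in C_c^\infty$ of arbitrarily small $H^{1/2}$ norm. But $v<1$ wherever $u$ is a classical solution.

(ii) Let $J$ be large and $\lambda=2^{4J}$. Take $u^1=e^{-it|D|}f$, $u^2=e^{-it|D|}g$ and zero data for $u^3$, where $\hat f=\sum_{j=1}^J2^j\1_{S_j}$, $\hat g=\1_S$, and
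\[
S_j=[1,2]\times[2^{-j},2^{1-j})\times[-2^{-j},2^{-j}],\qquad S=[\lambda,2\lambda]\times[-\lambda^{\frac12},\lambda^{\frac12}]^2.
\]
Then $\|f\|_2\sim J^{1/2}$. For $\xi'\in S_j$ and $\xi\in S$, both of the following quantities are positive:
\[
\mathfrak q=\xi_2'\xi_1-\xi_1'\xi_2\sim\lambda2^{-j},\qquad\Phi=|\xi|+|\xi'|-|\xi+\xi'|\sim4^{-j}.
\]
The profile of $(\partial_t-i|D|)u^3$ is the bilinear expression in $f,g$ with symbol $\mathfrak q(1-e^{-it\Phi})/(i\Phi)$. Its average over $[0,T]$ converges in $L^2$, as $T\to\infty$, to the expression with symbol $\mathfrak q/(i\Phi)$. The Fourier transform of the limit has modulus $\gtrsim\lambda\sum_j4^j|S_j|\sim\lambda J$ on half of $S$. Therefore
\[
\sup_t\|\partial u^3(t)\|_{H^r}\gtrsim J^{\frac12}\|\partial u^1(0)\|_{H^r}\|\partial u^2(0)\|_{H^r}.
\]
By bilinearity, the same holds for some choice of real or imaginary parts of $u^1$ and $u^2$. Normalize both to have a fixed small $H^r$ norm, and let $J\to\infty$. \qed

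\end{document}
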